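\documentclass[12pt]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sL}{\sqrt{\mathcal{L}}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Endpoint $L^p$ Estimates for the Grushin Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cL=-\Delta_{x'}-|x'|^2\Delta_{x''}$ be the Grushin operator on $\R^{d_1}\times\R^{d_2}$, and let $d=d_1+d_2$. For $1<p<\infty$, $p\ne2$, we find all $s$ for which $(I+\cL)^{-s/2}e^{i\sL}$ is bounded on $L^p$. If $d_1\ge2$, the condition is $s\ge(d-1)|1/p-1/2|$, exactly as in the Euclidean theorem of Miyachi and Peral. If $d_1=1$, the threshold is the same, but the endpoint estimate fails for every $p\neq2$. As an application, the bilinear Bochner-Riesz means of $\cL$ are bounded for all H\"older exponents if and only if their order exceeds $d-1/2$.
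\end{abstract}

\maketitle

\section{Introduction}

Fixed-time estimates for the wave equation lie behind much of the $L^p$ theory of spectral multipliers, because functions of the Laplacian, the Bochner-Riesz means among them, are superpositions of wave propagators. On $\R^n$, the solution of $\partial_t^2u=\Delta u$ with $u(0)=f$ and $\partial_tu(0)=0$ is $\cos(t\sqrt{-\Delta})f$. For $p\ne2$ it is less regular in $L^p$ than $f$. The exact loss was found by Miyachi and Peral.

\begin{theorem}\cite{Miy,Per}\label{thm:eucl}
Let $n\ge2$, $1<p<\infty$ and $s\ge0$. Then $(I-\Delta)^{-s/2}\cos\sqrt{-\Delta}$ is bounded on $L^p(\R^n)$ if and only if $s\ge(n-1)|\frac1p-\frac12|$.
\end{theorem}

Seeger, Sogge and Stein \cite{SSS} extended this, endpoint included, to elliptic operators on compact manifolds. We study the same question for the Grushin operator
\[
\cL=-\Delta_{x'}-|x'|^2\Delta_{x''},\qquad x=(x',x'')\in\R^d=\R^{d_1}\times\R^{d_2},\quad d_1,d_2\ge1,
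\]
whose ellipticity degenerates on $\{x'=0\}$. Its homogeneous dimension $Q=d_1+2d_2$ is larger than the topological dimension $d$.

M\"uller and Stein \cite{MSt94} and Hebisch \cite{Heb} discovered that on Heisenberg groups the multiplier theorem is governed by the topological dimension. For $\cL$ this was proved by Martini and Sikora \cite{MS} when $d_1\ge d_2$, and by Martini and M\"uller \cite{MM14} in general; see \cite{CO,Nie} for $p$-specific versions. The analogue of Theorem \ref{thm:eucl} is a stronger form of this principle, and it is known in far fewer cases. It holds on Heisenberg groups up to the endpoint by M\"uller and Stein \cite{MSt99}, on groups of Heisenberg type with the endpoint by M\"uller and Seeger \cite{MSe}, and on M\'etivier groups up to the endpoint by Martini and M\"uller \cite{MM24}. The preprints \cite{Prod,Free} treat products of M\'etivier and abelian groups, and the free two-step group on three generators. The loss is never smaller than the Euclidean one \cite{MMN}. On the other hand, \cite{Thr} gives two-step groups on which the Euclidean multiplier threshold fails, and shows that endpoint estimates may depend on the sub-Laplacian.

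For the Grushin operator, the expected loss is
\[
s(p):=(d-1)\Big|\frac1p-\frac12\Big|.
\]
Meyer \cite{Mey} proved the estimate for $s>s(p)$ when $d_1=d_2=1$ and the data are supported in a strip $|x'|\le C$. For $d_2=1$, Jotsaroop and Thangavelu \cite{JT} showed that $\sin(t\sL)/\sL$ is bounded on $L^p$ if $|1/p-1/2|<1/(d_1+2)$. In general, \cite{MM14} gives the estimate for $s>d|1/p-1/2|$. Space-time estimates were recently obtained by Singh \cite{Sin}.

Our main result settles the problem for all $d_1,d_2$. Its answer at the endpoint depends on $d_1$.

\begin{theorem}\label{thm:main}
Let $1<p<\infty$, $p\ne2$, $s\ge0$ and $t\ne0$. Then $(I+t^2\cL)^{-s/2}e^{it\sL}$ is bounded on $L^p(\R^d)$ if and only if one of the following holds:
\begin{enumerate}
\item $d_1\ge2$ and $s\ge s(p)$;
\item $d_1=1$ and $s>s(p)$.
\end{enumerate}
The norm does not depend on $t$. The same statements hold with $\cos(t\sL)$ in place of $e^{it\sL}$.
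\end{theorem}

Thus Theorem \ref{thm:eucl} carries over unchanged when $d_1\ge2$. When $d_1=1$, and in particular on the Grushin plane, it has the correct threshold but its endpoint is false. The positive part rests on the following bound for the Poisson semigroup at complex times.

\begin{theorem}\label{thm:poisson}
Let $\re z>0$ and $\Lambda=2|z|/\re z$. Then
\[
\|e^{-z\sL}\|_{L^1\to L^1}\le C\begin{cases}\Lambda^{(d-1)/2}&\text{if }d_1\ge2,\\ \Lambda^{(d-1)/2}(\log\Lambda)^2&\text{if }d_1=1.\end{cases}
\]
\end{theorem}

We do not claim that the power of the logarithm is optimal.

Our starting point was the work of Bagchi, Molla and Singh \cite{BMS} on the bilinear Bochner-Riesz means
\[
\cB^\alpha(f,g)(x)=(I-\cL\otimes I-I\otimes\cL)_+^\alpha(f\otimes g)(x,x),\qquad\alpha>0.
\]
They aimed at the Euclidean results of \cite{BGSY,LW} with $n$ replaced by $d$. On $\R^n$ the means map $L^1\times L^1$ to $L^{1/2}$ exactly when $\alpha>n-1/2$. For $\cL$, the condition in \cite{BMS} is $\alpha>d$ if $d_1\ge d_2$ and $\alpha>d+1$ otherwise, and the gap is attributed there to the lack of an explicit kernel. The later improvements in \cite{Sin} concern $p_1,p_2\ge2$. Wave estimates close this gap.

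\begin{theorem}\label{thm:bil}
Let $1\le p_1,p_2\le\infty$ and $1/p=1/p_1+1/p_2$. Then $\cB^\alpha$ is bounded from $L^{p_1}\times L^{p_2}$ to $L^p$ in each of the following cases:
\begin{enumerate}
\item $\alpha>\frac12+s(p_1)+s(p_2)$;
\item $p_1,p_2\le2$ and $\alpha>d(\frac1p-1)-(\frac1{\max\{p_1,p_2\}}-\frac12)$.
\end{enumerate}
It is bounded for all $1\le p_1,p_2\le\infty$ if and only if $\alpha>d-\frac12$.
\end{theorem}

Condition (2) is the condition of Liu and Wang \cite{LW} with $n=d$. We do not determine the critical order for each individual pair $(p_1,p_2)$.

We now describe the method. The wave front of $\cL$ has caustics and, for sources on $\{x'=0\}$, infinitely many sheets. There is also no group structure with which to move the source to a fixed point. We write the kernel of $e^{-z\sL}$ exactly as an integral, over one real variable $\tau$, of complex Poisson kernels of $\R^{d_2}$. We then integrate by parts once in $\tau$, and integrate in $x'$ before $\tau$. For fixed $\tau$ the critical set is essentially a sphere in $x'$, so we need no lower bound on the second derivative of the phase and no analysis of caustics. At frequency $R$, the resulting bound for the range $\tau\sim2^l\ge1$ is essentially $2^{-l(d_1-1)/2}R^{(d-1)/2}$. For $d_1=1$ there is no decay in $l$. The counterexample exploits this: waves of many different frequencies start on the same set and end on disjoint sets, each with the full loss.

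The use of subordination together with Mehler's formula for wave estimates is due to M\"uller and Seeger \cite{MSe}. Complex integral formulas for wave kernels on the Heisenberg group and the Grushin plane appear in \cite{GHK}. To sum over frequencies we follow the exceptional set scheme of \cite{SSS} and use the sharp function of \cite{FS}.

Section \ref{sec:pre} collects standard facts, and Section \ref{sec:ker} contains the kernel estimates. Theorem \ref{thm:poisson} is deduced in Section \ref{sec:poisson}. In Section \ref{sec:main} we reduce Theorem \ref{thm:main} to two claims, which are proved in Sections \ref{sec:gain} and \ref{sec:fail}. Section \ref{sec:bil} treats the bilinear means.

We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the dimensions, the exponents and fixed cutoff functions, and $A\sim B$ if also $B\lesssim A$. We put $\br a=1+|a|$. The product $V\cdot V$ on $\mathbb C^{d_1}$ is bilinear. We fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

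\section{Preliminaries}\label{sec:pre}

Let $f^\lambda(x')=\int f(x',x'')e^{-i\lambda\cdot x''}dx''$ and $[k]=2k+d_1$. For $\lambda\ne0$, let $P_k^\lambda$ be the spectral projection of $-\Delta_{x'}+|\lambda|^2|x'|^2$ for the eigenvalue $[k]|\lambda|$. Then
\[
(F(\cL)f)^\lambda=\sum_{k\ge0}F([k]|\lambda|)P_k^\lambda f^\lambda.
\]
Mehler's formula \cite{Tha} states that, for $\re w>0$ and $x',a\in\R^{d_1}$,
\begin{equation}\label{eq:mehler}
\sum_{k\ge0}e^{-w[k]/2}P_k^\lambda(x',a)=\Big(\frac{|\lambda|}{2\pi\sinh w}\Big)^{d_1/2}e^{-|\lambda|\psi(w)}.
\end{equation}
Here the power is the holomorphic branch that is positive for $w>0$, and
\begin{equation}\label{eq:psi}
\psi(w)=\frac{(|x'|^2+|a|^2)\cosh w-2x'\cdot a}{2\sinh w}=\frac{|x'+a|^2}4\tanh\frac w2+\frac{|x'-a|^2}4\coth\frac w2.
\end{equation}

Let $\varrho$ be the control distance of $\cL$. We use the following known facts, in which $1\le p\le\infty$.
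\begin{enumerate}
\item[(P1)] The norm $\|F(t\sL)\|_{p\to p}$ does not depend on $t>0$. It is unchanged if $F$ is replaced by $\overline F$, or $p$ by $p'$.
\item[(P2)] The kernel of $\cos(t\sL)$ is supported where $\varrho(x,y)\le|t|$. On this set $|x''-y''|\le|t|(|t|+|y'|)$.
\item[(P3)] For even $F\in\mathcal S(\R)$, the norm $\|F(\sL)\|_{p\to p}$ is bounded by a Schwartz seminorm of $F$. For $t>0$, the operator $e^{-t\sL}$ is a contraction on $L^p$, and $\|\nabla_{x'}e^{-t\sL}f\|_\infty\lesssim t^{-1}\|f\|_\infty$.
\end{enumerate}
Property (P1) follows from the dilations $(x',x'')\mapsto(tx',t^2x'')$ and the fact that $\cL$ is real and self-adjoint. For (P2) see \cite{RS}. For (P3), recall from \cite{MS} that $\cL$ is the image of a sub-Laplacian on a stratified group under a measure preserving action, and that the $\partial_{x'_j}$ are images of horizontal fields. Schwartz functions of the sub-Laplacian have Schwartz kernels \cite{Hul}. This gives the first assertion, as well as the bound $Ct^{-1/2}$ for $\nabla_{x'}e^{-t\cL}$. The rest follows by subordination to the heat semigroup.

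\begin{lemma}\label{lem:symbol}
If $|u^kF^{(k)}(u)|\le C_k\min\{u,1/u\}$ for all $u>0$ and $k\ge0$, then $F(\sL)$ is bounded on $L^p$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
By (P1) and (P3), a smooth piece of $F$ supported in $u\sim2^j$ gives an operator of norm $O(2^{-|j|})$.
\end{proof}

The next lemma is a form of the transplantation principle of \cite{KST}.

\begin{lemma}\label{lem:transplant}
If $F$ is bounded and continuous and $F(\cL)$ is bounded on $L^p(\R^d)$, then so is $F(-\Delta)$. If $\alpha>0$ and $\cB^\alpha$ maps $L^1\times L^1$ boundedly to $L^{1/2}$, then so does the Euclidean bilinear Bochner-Riesz mean of order $\alpha$ on $\R^d$.
\end{lemma}

\begin{proof}
Conjugation by $f\mapsto f(x'-\rho e_1,x''/\rho)$ preserves the operator norms in question. It turns $\cL$ into $\cL_\rho=-\Delta_{x'}-|e_1+x'/\rho|^2\Delta_{x''}$. As $\rho\to\infty$, we have $\cL_\rho f\to-\Delta f$ in $L^2$ for $f$ in the common core $C_c^\infty$. Hence $F(\cL_\rho)\to F(-\Delta)$ strongly on $L^2$, and Fatou's lemma gives the first assertion.

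For the second, there is $k\in L^1(\R)$ with $(1-u)_+^\alpha=\int k(t)e^{itu}dt$ for $u\ge0$. So the bilinear mean of $\cL_\rho$ equals $\int k(t)(e^{it\cL_\rho}f)(e^{it\cL_\rho}g)\,dt$. For $f,g\in L^2$ it converges in $L^1$ to the Euclidean mean, and we apply Fatou's lemma again.
\end{proof}

For $\gamma\ge0$ and $\re\zeta>0$, define functions on $\R^{d_2}$ by
\[
G_\gamma(\zeta)(x'')=\frac1{(2\pi)^{d_2}}\int_{\R^{d_2}}|\lambda|^\gamma e^{-\zeta|\lambda|}e^{i\lambda\cdot x''}d\lambda,\qquad\widetilde G_\gamma(\zeta)=(\re\zeta)^\gamma G_\gamma(\zeta).
\]
Then $\partial_\zeta G_\gamma=-G_{\gamma+1}$ and $\|\widetilde G_\gamma(\zeta)\|_\infty\lesssim(\re\zeta)^{-d_2}$. For $t>0$, the Poisson kernel $G_0(t)$ is a probability density, and $G_\gamma(\zeta)*G_0(t)=G_\gamma(\zeta+t)$.

\begin{lemma}\label{lem:G}
Let $R\ge2$ and $|\im\zeta|\le R\re\zeta$. For $\gamma\ge1/2$,
\begin{equation}\label{eq:G}
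\int_{\R^{d_2}}|\widetilde G_\gamma(\zeta)(x'')|\Big(1+\frac{\big||x''|-|\im\zeta|\big|}{\re\zeta}\Big)^{1/4}dx''\lesssim R^{(d_2-1)/2}.
\end{equation}
Moreover, $\|G_0(\zeta)\|_1\lesssim R^{(d_2-1)/2}\log R$.
\end{lemma}

\begin{proof}
By scaling we may take $\zeta=1+it$ with $|t|\le R$. Use polar coordinates, the asymptotics of the Fourier transform of the sphere, and integration by parts in $|\lambda|$. For every $N$, the smooth piece $|\lambda|\sim2^j$ of $G_\gamma(\zeta)$ is then bounded by
\[
C_N2^{j\gamma}(1+2^j)^{-N}2^{jd_2}(1+2^j|x''|)^{-(d_2-1)/2}\big(1+2^j\big||x''|-|t|\big|\big)^{-N}.
\]
Its contribution to \eqref{eq:G} is $\lesssim2^{j\gamma}(1+2^j)^{-N}(1+2^{-j})^{1/4}(1+2^jR)^{(d_2-1)/2}$. Summing over $j\in\mathbb Z$ gives \eqref{eq:G}.

For the last assertion, start from $\|G_0(R)\|_1=1$ and integrate $\partial_\zeta G_0=-G_1$ along the segments from $R$ to $R+it$ to $1+it$. On these segments $\|G_1(\zeta)\|_1\lesssim R^{(d_2-1)/2}/\re\zeta$.
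\end{proof}

\section{Kernel estimates}\label{sec:ker}

For $R>0$ put
\[
z=R^{-1}+i,\qquad W_R=e^{-z\sL},\qquad\nu=\frac{d_1+1}2.
\]
In this section $R\ge2$. All constants are independent of $R$ and of the source point $a\in\R^{d_1}$.

\begin{proposition}\label{prop:formula}
We have $W_Rf(x)=\int\cK(x',y',x''-y'')f(y)\,dy$, where
\begin{equation}\label{eq:formula}
\cK(x',a,\cdot)=\int_0^\infty A(\tau)\,G_\nu(\zeta)\,d\tau,
\end{equation}
\[
A(\tau)=(2\pi)^{-\nu}z^{1/2}\tau^{-3/2}(\sinh z\tau)^{-d_1/2},\qquad\zeta=\zeta(\tau,x',a)=\frac z{2\tau}+\psi(z\tau).
\]
The function $\cK$ is bounded and continuous, symmetric in $x',a$, and even in $x''$.
\end{proposition}

\begin{proof}
The identity $\int_0^\infty\tau^{-3/2}e^{-b/\tau-c\tau}d\tau=\sqrt{\pi/b}\,e^{-2\sqrt{bc}}$ and analytic continuation in $z$ give
\[
e^{-z\sqrt{[k]|\lambda|}}=\Big(\frac{z|\lambda|}{2\pi}\Big)^{1/2}\int_0^\infty e^{-z|\lambda|/(2\tau)}e^{-z\tau[k]/2}\tau^{-3/2}d\tau.
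\]
Multiply by $P_k^\lambda(x',a)$, which grows at most polynomially in $k$, and sum by \eqref{eq:mehler}. Then invert the Fourier transform in $\lambda$. The last step is justified because $\re\zeta\ge1/(2R\tau)$ by \eqref{eq:psi}, and $\int_0^\infty|A(\tau)|\tau^{\nu+d_2}d\tau<\infty$. The remaining assertions are read off from the formula.
\end{proof}

To study the phase $\zeta$, we introduce
\[
u=\frac\tau R,\qquad w=z\tau=u+i\tau,\qquad\sigma=|\sinh w|,
\]
so that $\sigma^2=\sinh^2u+\sin^2\tau=\cosh^2u-\cos^2\tau$. We also put
\[
\xi=\frac\tau\sigma(x'\cosh u-a\cos\tau),\qquad E=1+|\xi|^2+\tau^2|a|^2,\qquad\ell=\Big|1-\frac2E\Big|\le1,
\]
\[
\delta=\frac u\sigma=\frac\tau{R\sigma}\le1,\qquad\theta=\min\{1,\tau\br a\},\qquad\kappa=\delta^{1/2}\theta+\delta^{2/3}.
\]
The phase will be nearly stationary where $\ell\lesssim\kappa$. Note that $\delta\le\kappa\le2\delta^{1/2}$. For fixed $\tau$ and $a$,
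\begin{equation}\label{eq:jac}
dx'=\Big(\frac\sigma{\tau\cosh u}\Big)^{d_1}d\xi.
\end{equation}
For $0<\tau\le2R$ we have $u\le2$, and it follows from the definitions that
\begin{equation}\label{eq:elem}
\sigma\lesssim\min\{1,\tau\},\qquad|\sigma'|\lesssim1,\qquad|A'|\lesssim|A|/\sigma,\qquad|\kappa'|\lesssim\kappa/\sigma\ \text{ a.e.}
\end{equation}
Moreover $\sigma\sim\tau$ for $\tau\le1$. Derivatives in $\tau$ are always taken with $x'$ and $a$ fixed.

\begin{lemma}\label{lem:phase}
For all $\tau>0$,
\begin{equation}\label{eq:re}
\re\zeta=\frac{u+(E-1)\tanh u}{2\tau^2},\qquad|\im\zeta|\le R\re\zeta.
\end{equation}
Define $q$ by $\partial_\tau\zeta=-zq/(2\tau^2)$. For $0<\tau\le2R$ we have
\begin{enumerate}
\item $\re\zeta\sim E/(R\tau)$ and $|\nabla_a\zeta|\lesssim E^{1/2}/\tau$;
\item $|\partial_\tau E|\lesssim E/\sigma$ and $|\nabla_aE|\lesssim E\tau/\sigma$;
\item $|q-(2-E)|\lesssim\delta E$;
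\item $|\partial_\tau q|\lesssim\theta^2E/\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\re\coth w=\sigma^{-2}\sinh u\cosh u$ and $\re(1/\sinh w)=\sigma^{-2}\sinh u\cos\tau$. Hence
\[
\re\psi(w)=\frac{\tanh u}{2\sigma^2}\big(|x'\cosh u-a\cos\tau|^2+\sigma^2|a|^2\big),
\]
which is the identity in \eqref{eq:re}. The numbers $\tanh(w/2)$ and $\coth(w/2)$ are positive multiples of $\sinh u\pm i\sin\tau$, and $|\sin\tau|\le R\sinh u$. So they lie, as does $z$, in the convex cone $|\im|\le R\re$. By \eqref{eq:psi}, $\zeta$ lies in this cone too.

Let $V=(x'-a\cosh w)/\sinh w$. Differentiation gives
\[
\nabla_a\psi=-V,\qquad\psi'(w)=\tfrac12(|a|^2-V\cdot V),\qquad\partial_wV=-a-V\coth w.
\]
Since $\cos\tau=\cosh(w-u)=\cosh w\cosh u-\sinh w\sinh u$, we also have
\begin{equation}\label{eq:V}
\tau V=\frac{\omega\,\xi}{\cosh u}-\tau a\tanh u,\qquad\omega=\frac\sigma{\sinh w},\quad|\omega|=1.
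\end{equation}
Thus $|\tau V|\lesssim E^{1/2}$. Together with \eqref{eq:re}, this proves (1).

Next,
\[
\partial_\tau\xi=\Big(\frac1\tau-\frac{\sigma'}\sigma\Big)\xi+\frac\tau\sigma\big(R^{-1}x'\sinh u+a\sin\tau\big).
\]
Here $\sinh u\le\sigma$, $|\sin\tau|\le\sigma$ and $\tau|x'|\le\sigma|\xi|+\tau|a|\lesssim E^{1/2}$. So $|\partial_\tau\xi|\lesssim E^{1/2}/\sigma$. Also $|\nabla_a\xi|\lesssim\tau/\sigma$. Now (2) follows from \eqref{eq:elem}.

The formula for $\psi'$ gives $q=1-\tau^2|a|^2+\tau^2V\cdot V$. We have $|\omega^2+1|=2|\re\omega|\le2\sinh u/\sigma\lesssim\delta$ and $\tanh u\le u\lesssim\delta$. Hence \eqref{eq:V} yields $\tau^2V\cdot V=-|\xi|^2+O(\delta E)$, which is (3).

Finally,
\[
\tau\partial_\tau q=-2\tau^2|a|^2+2(1-w\coth w)\,\tau^2V\cdot V-2w\,\tau^2V\cdot a.
\]
If $\tau\ge1$, then $\theta=1$ and each term is $O(E\tau/\sigma)$. If $\tau\le1$, then $|1-w\coth w|\lesssim\tau^2$, and each term is both $O(E)$ and $O(E\tau^2\br a^2)$. Since $\sigma\sim\tau$ in this case, (4) follows.
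\end{proof}

By \eqref{eq:jac} and Lemma \ref{lem:phase}(1),
\begin{equation}\label{eq:measure}
|A(\tau)|(\re\zeta)^{-\nu}dx'\,d\tau\sim R^\nu\Big(\frac\sigma\tau\Big)^{d_1/2}E^{-\nu}\,d\xi\,\frac{d\tau}\tau\qquad(0<\tau\le2R).
\end{equation}
Since $2\nu=d_1+1$, we also have
\begin{equation}\label{eq:intE}
\int_{\R^{d_1}}E^{-\nu}d\xi\sim(1+\tau|a|)^{-1}.
\end{equation}

\begin{lemma}\label{lem:tail}
We have $\int_{|x''|>16\br a}|\cK(x',a,x'')|\,dx\lesssim1$.
\end{lemma}

\begin{proof}
Write
\[
W_R=\frac1\pi\int_\R\frac z{z^2+t^2}\cos(t\sL)\,dt,
\]
and insert $1=\chi(t/2)+\sum_{j\ge1}(\chi(2^{-j-1}t)-\chi(2^{-j}t))$. By (P2), the first term gives an operator whose kernel is supported where $|x''-y''|\le16\br{y'}$. Since $|z|^2\le5/4$, the $j$-th term of the sum gives $2^{-j}F_j(2^j\sL)$, where the $F_j$ are even and bounded in $\mathcal S(\R)$, uniformly in $j$ and $R$. By (P1) and (P3), the sum of these operators has norm $O(1)$ on $L^1$. Apply this to an approximate identity at $(a,0)$, and use the continuity of $\cK$ and Fatou's lemma.
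\end{proof}

We now carry out the integration by parts. Put $\tau_0=R^{-\nu-1}/\br a$ and
\[
m_a(\tau,x')=|A(\tau)|(\re\zeta)^{-\nu}(1+\ell/\kappa)^{-3/2},\qquad\tau_0\le\tau\le2R.
\]

\begin{proposition}\label{prop:dec}
There is a decomposition $\cK=\cK^0+\cK^1+\cK^\infty$ such that
\begin{equation}\label{eq:ends}
\int\sup_{x''}|\cK^0(x',a,x'')|\,dx'\lesssim\br a^{-d_2},\qquad\int|\cK^\infty(x',a,x'')|\,dx\lesssim R^{d_2/2},
\end{equation}
and
\begin{equation}\label{eq:K1}
\cK^1(x',a,\cdot)=\int_{\tau_0}^{2R}\big(c_0\widetilde G_\nu(\zeta)+c_1\widetilde G_{\nu-1}(\zeta)\big)\,d\tau,
\end{equation}
where $c_0,c_1$ are functions of $(\tau,x',a)$ with $|c_0|+|c_1|\lesssim m_a$.
\end{proposition}

\begin{proof}
Define $\cK^0$, $\cK^1$ and $\cK^\infty$ by inserting in \eqref{eq:formula} the factors $\chi(\tau/\tau_0)$, $\phi(\tau)=\chi(\tau/R)-\chi(\tau/\tau_0)$ and $1-\chi(\tau/R)$, respectively.

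We have $\|\widetilde G_\nu(\zeta)\|_\infty\lesssim(R\tau)^{d_2}$. By \eqref{eq:measure} and \eqref{eq:intE}, the first integral in \eqref{eq:ends} is $\lesssim R^\nu(R\tau_0)^{d_2}\le\br a^{-d_2}$.

For $\tau\ge R$ we have $\sigma\sim\cosh u\sim e^u$ and $\re\zeta\gtrsim\tau^{-2}(u+|\xi|^2)$. By \eqref{eq:jac},
\[
\int(\re\zeta)^{-\nu}dx'\lesssim\tau u^{-1/2}=(R\tau)^{1/2}.
\]
By \eqref{eq:re} and Lemma \ref{lem:G}, the second integral in \eqref{eq:ends} is therefore
\[
\lesssim R^{(d_2-1)/2}\int_R^\infty\tau^{-3/2}e^{-\tau/(2R)}(R\tau)^{1/2}d\tau\lesssim R^{d_2/2}.
\]

For $\cK^1$, put $D=|q|^2+\kappa^2E^2$. By Lemma \ref{lem:phase}(3) and $\delta\le\kappa$, we have $D\sim E^2(\ell+\kappa)^2$. Since $\partial_\tau[G_{\nu-1}(\zeta)]=zqG_\nu(\zeta)/(2\tau^2)$,
\[
G_\nu(\zeta)=\frac{\kappa^2E^2}DG_\nu(\zeta)+\frac{2\tau^2\bar q}{zD}\,\partial_\tau[G_{\nu-1}(\zeta)].
\]
Integrating the second term by parts gives \eqref{eq:K1} with
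\[
c_0=\phi A\frac{\kappa^2E^2}D(\re\zeta)^{-\nu},\qquad c_1=-\frac2z\,\partial_\tau\Big(\frac{\phi A\tau^2\bar q}D\Big)(\re\zeta)^{1-\nu}.
\]
Clearly $|c_0|\lesssim m_a$. By $|\phi'|\lesssim1/\tau$, \eqref{eq:elem} and Lemma \ref{lem:phase}(2),(4),
\[
\Big|\partial_\tau\Big(\frac{\phi A\tau^2\bar q}D\Big)\Big|\lesssim\frac{|A|\tau^2}\sigma\Big(\frac1{D^{1/2}}+\frac{\theta^2E}D\Big).
\]
As $\tau^2\sigma^{-1}\re\zeta\sim\delta E$, we get
\[
|c_1|\lesssim|A|(\re\zeta)^{-\nu}\Big(\frac\delta{\ell+\kappa}+\frac{\delta\theta^2}{(\ell+\kappa)^2}\Big).
\]
This is $\lesssim m_a$, because $\delta\le\kappa^{3/2}$, $\delta\theta^2\le\kappa^2$ and $\ell+\kappa\le3$.
\end{proof}

It remains to integrate $m_a$. For the endpoint we also need to know where its mass lies, and for this we put
\[
\Theta=\Theta(\tau,x',a)=\tau\br a+\frac1{\tau\br a}+\frac\tau\sigma+\frac\ell\kappa\ \ge2.
\]

\begin{lemma}\label{lem:mass}
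If $d_1\ge2$ and $1\le M\le R^{1/2}$, then
\[
\iint m_a\,dx'd\tau\lesssim R^{d_1/2},\qquad\iint_{\Theta>M}m_a\,dx'd\tau\lesssim M^{-1/4}R^{d_1/2}.
\]
If $d_1=1$, then $\iint m_a\,dx'd\tau\lesssim R^{1/2}\log R$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:shell}
\int_{\R^{d_1}}E^{-\nu}(1+\ell/\kappa)^{-5/4}d\xi\lesssim\begin{cases}\kappa(1+\tau|a|)^{-1}&\text{if }d_1\ge2,\\ \kappa\,|1-\tau^2a^2|^{-1/2}&\text{if }d_1=1.\end{cases}
\end{equation}
Where $E\ge4$ we have $\ell\ge1/2$, and \eqref{eq:intE} suffices in both cases. Where $E\le4$ we have $|\xi|\le2$, $\tau|a|\le2$ and $\ell\sim|b-|\xi|^2|$, with $b=1-\tau^2|a|^2$. If $d_1\ge2$, use $|\xi|^2$ as radial variable; the Jacobian $c|\xi|^{d_1-2}$ is bounded. If $d_1=1$, use $|b-\xi^2|\ge|b|^{1/2}\big||b|^{1/2}-|\xi|\big|$. This proves \eqref{eq:shell}. We shall also use that $(\sigma/\tau)^{1/2}\kappa\le2R^{-1/2}$.

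Case I: $d_1\ge2$. It suffices to show that
\[
R^{-\nu}\iint\min\{\Theta,R^{1/2}\}^{1/4}m_a\,dx'd\tau\lesssim R^{-1/2}.
\]
For $\tau\ge1$ we have $\Theta\lesssim(\tau/\sigma)(1+\tau|a|)(1+\ell/\kappa)$. By \eqref{eq:measure} and \eqref{eq:shell}, this range contributes
\[
\lesssim R^{-1/2}\int_1^{2R}\Big(\frac\sigma\tau\Big)^{d_1/2-3/4}\frac{d\tau}\tau\lesssim R^{-1/2}.
\]
For $\tau\le1$ put $v=\tau\br a$. Then
\[
\Theta\lesssim(v+v^{-1})(1+\ell/\kappa),\qquad1+\tau|a|\sim1+v,\qquad\kappa\sim R^{-1/2}\min\{1,v\}+R^{-2/3}.
\]
So this range contributes
\[
\lesssim R^{-1/2}\int_0^\infty\frac{\min\{1,v\}(v+v^{-1})^{1/4}}{1+v}\frac{dv}v+R^{-2/3+1/8}\int_{R^{-\nu-1}}^\infty\frac{dv}{v(1+v)}\lesssim R^{-1/2}.
\]

Case II: $d_1=1$. Now $\nu=1$, and \eqref{eq:measure} and \eqref{eq:shell} give
\[
\iint m_a\,dx'd\tau\lesssim R^{1/2}\int_{\tau_0}^{2R}|1-\tau^2a^2|^{-1/2}\frac{d\tau}\tau.
\]
The part $\tau|a|\ge1/2$ of the last integral is $O(1)$. On the remaining part, $|1-\tau^2a^2|\sim1$ and $R^{-2}\le\tau\br a\le3R$, so that part is $O(\log R)$.
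\end{proof}

\section{Proof of Theorem \ref{thm:poisson}}\label{sec:poisson}

Let $R\ge2$. By Lemma \ref{lem:tail} and \eqref{eq:ends},
\[
\int|\cK(x',a,x'')|\,dx\lesssim R^{d_2/2}+\int|\cK^1(x',a,x'')|\,dx,
\]
and $d_2\le d-1$. We estimate the last integral by \eqref{eq:K1} and Lemmas \ref{lem:G} and \ref{lem:mass}. If $d_1\ge2$, then $\nu-1\ge1/2$, and the integral is $\lesssim R^{(d_2-1)/2}R^{d_1/2}=R^{(d-1)/2}$. If $d_1=1$, each of the two lemmas contributes an extra factor $\log R$. This proves the theorem for $z=R^{-1}+i$ with $R\ge2$.

For $0<R<2$, use $W_R=W_2\,e^{-(1/R-1/2)\sL}$ and (P3). Every non-real $z$ reduces to one of these cases by (P1), and real $z$ is covered by (P3). \qed

\medskip
The operator $e^{\sL}\chi(\sL)$ is bounded on every $L^p$, by (P3) and Lemma \ref{lem:symbol} applied to $(e^u-1)\chi(u)$. So Theorem \ref{thm:poisson}, interpolation with $L^2$ and duality give
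\begin{equation}\label{eq:local}
\|e^{it\sL}\chi(\sL)\|_{p\to p}\le C_\varepsilon(1+|t|)^{s(p)+\varepsilon},\qquad1\le p\le\infty,
\end{equation}
for every $\varepsilon>0$. If $d_1\ge2$, we may take $\varepsilon=0$.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{Step I: Reduction to the Poisson semigroup}
By (P1) we may take $t=-1$. Also by (P1), a bound for the exponential implies the same bound for the cosine. It is therefore enough to prove sufficiency for the exponential and necessity for the cosine.

Lemma \ref{lem:symbol} applies to $(1+u)^s(1+u^2)^{-s/2}-1$. So for sufficiency we may work with $U_s=(I+\sL)^{-s}e^{-i\sL}$. For $\re s>0$,
\begin{equation}\label{eq:U}
U_s=\frac1{\Gamma(s)}\int_0^\infty R^{-s}e^{-1/R}\,W_R\,\frac{dR}R.
\end{equation}
Theorem \ref{thm:poisson}, interpolation and duality give $\|W_R\|_{p\to p}\lesssim(1+R)^{s(p)}\log^2(2+R)$. Hence $U_s$ is bounded on $L^p$ whenever $s>s(p)$. This holds for all $d_1\ge1$ and all $1\le p\le\infty$.

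\subsection{Step II: The endpoint for \texorpdfstring{$d_1\ge2$}{d1 at least 2}}
Put $s_1=(d-1)/2$. We claim that there is $c>0$ with the following property. If $R\ge2$, if $B\subset\R^{d_1}$ is a Euclidean ball of radius $r$, and if $b$ is supported in $B$ with $|b|\le|B|^{-1}$, then
\begin{equation}\label{claim:gain}
\int_{\R^d}\Big|\int\cK(x',a,x'')b(a)\,da\Big|\,dx\lesssim R^{s_1}\big((Rr)^{-c}+R^{-c}\big).
\end{equation}
The claim is proved in Section \ref{sec:gain}. Here we show that it implies the endpoint estimate.

For a function $F$ on $\R^d$, let $\operatorname{osc}_BF(x'')$ be the mean oscillation of $F(\cdot,x'')$ over $B$. Put $F^\#(x)=\sup_{B\ni x'}\operatorname{osc}_BF(x'')$. Let $f\in L^2\cap L^\infty$ and $R\ge2$. By \eqref{claim:gain}, duality and the symmetry of $\cK$,
\[
\operatorname{osc}_BW_Rf(x'')\le\frac2{|B|}\int_B|W_Rf(a,x'')|\,da\lesssim R^{s_1}\big((Rr)^{-c}+R^{-c}\big)\|f\|_\infty.
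\]
On the other hand, $W_R=e^{-\sL/(2R)}W_{2R}$. So the gradient bound in (P3) and Theorem \ref{thm:poisson} give
\[
\operatorname{osc}_BW_Rf(x'')\lesssim Rr\,R^{s_1}\|f\|_\infty.
\]
In \eqref{eq:U}, use the first bound when $Rr\ge1$ and the second when $Rr<1$. For $R<2$, use $\|W_Rf\|_\infty\lesssim\|f\|_\infty$ instead. The resulting integral is bounded uniformly in $r$, and hence
\[
\|(U_sf)^\#\|_\infty\lesssim|\Gamma(s)|^{-1}\|f\|_\infty\lesssim e^{\pi|\im s|/2}\|f\|_\infty\qquad(\re s=s_1).
\]
For $\re s=0$, the maximal theorem in $x'$ gives $\|(U_sf)^\#\|_2\lesssim\|f\|_2$.

As in \cite{FS}, we linearize the sharp function and apply Stein's interpolation theorem to the resulting analytic family. Since $s_1(1-2/p)=s(p)$, this gives
\[
\|(U_{s(p)}f)^\#\|_p\lesssim\|f\|_p
\]
for $2<p<\infty$ and simple $f$. For almost every $x''$, the function $U_{s(p)}f(\cdot,x'')$ lies in $L^2(\R^{d_1})$. So the Fefferman-Stein inequality $\|F\|_p\lesssim\|F^\#\|_p$ on $\R^{d_1}$ applies to it \cite[Theorem 5]{FS}. Integrating in $x''$, we find that $U_{s(p)}$ is bounded on $L^p$. The case $1<p<2$ follows by duality.

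\subsection{Step III: Necessity}
The condition $s\ge s(p)$ is necessary by Lemma \ref{lem:transplant} and Theorem \ref{thm:eucl}. By duality, it only remains to prove the following claim:
\begin{equation}\label{claim:fail}
\big\|(I+\cL)^{-s(p)/2}\cos\sL\big\|_{p\to p}=\infty\qquad\text{if }d_1=1\text{ and }1<p<2.
\end{equation}
This is done in Section \ref{sec:fail}.

\section{Proof of the claim (\ref{claim:gain}) for \texorpdfstring{$d_1\ge2$}{d1 at least 2}}\label{sec:gain}

If $r>R^{-1/2}$, we cover $B$ by $O((rR^{1/2})^{d_1})$ balls of radius $R^{-1/2}$ and split $b$ accordingly. It is therefore enough to assume $r\le R^{-1/2}$ and to bound the left side of \eqref{claim:gain} by $CR^{s_1}N^{-2c}$, where $N=Rr\le R^{1/2}$. By Theorem \ref{thm:poisson}, we may assume that $N$, and hence $R$, is large. Let $a_0$ be the center of $B$, so that $\br{a_0}/2\le\br a\le2\br{a_0}$ for $a\in B$. Put
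\[
M=N^{1/(6d_2+10)}\le R^{1/32}.
\]
We shall obtain the bound $CR^{s_1}M^{-1/4}$.

Call $(\tau,x',a)$ \emph{good} if $a\in B$ and $\Theta(\tau,x',a)\le M$.

\subsection{Step I: The exceptional set}
We construct a measurable set $\Omega\subset\R^d$ such that
\begin{equation}\label{eq:Omega}
|\Omega|\lesssim M^{d_2+5}\,r\,\br{a_0}^{d_2},
\end{equation}
and such that $(x',x'')\in\Omega$ whenever there is a good triple $(\tau,x',a)$ with
\begin{equation}\label{eq:near}
\big||x''|-|\im\zeta(\tau,x',a)|\big|\le M\re\zeta(\tau,x',a).
\end{equation}

A good triple has $1/(2M)\le\tau\br{a_0}\le2M$. Cover this range of $\tau$ by $O(MR^{1/2})$ intervals $I=[\tau_I,(1+R^{-1/2})\tau_I]$, with each $\tau_I$ in the range. These intervals lie in $(0,2R]$.

Fix $I$ and $x'$, and suppose that $(\tau,x',a)$ is good for some $(\tau,a)\in I\times B$. At this triple,
\[
\sigma\ge\tau/M,\qquad\delta\le M/R,\qquad\ell\le M\kappa\le2M^{3/2}R^{-1/2}.
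\]
Since $|\sigma'|\lesssim1$ and $MR^{-1/2}$ is small, we have $\sigma\gtrsim\tau_I/M$ and $\delta\lesssim M/R$ throughout $I$. By Lemma \ref{lem:phase}(2) and $r\le R^{-1/2}$, the function $\log E$ varies by $O(MR^{-1/2})$ over $I\times B$. Using also Lemma \ref{lem:phase}(3), we conclude that
\[
|E-2|+|q|\lesssim M^2R^{-1/2}\qquad\text{throughout }I\times B.
\]
Hence, on $I\times B$,
\[
|\partial_\tau\zeta|\lesssim\frac{M^2R^{-1/2}}{\tau_I^2},\qquad|\nabla_a\zeta|\lesssim\frac1{\tau_I},\qquad\re\zeta\sim\frac1{R\tau_I}.
\]
As $r\ge1/R$, both the variation of $\zeta$ over $I\times B$ and the right side of \eqref{eq:near} are $O(M^2r/\tau_I)$. So we may take $\Omega=\bigcup_I\Omega_I$, where $\Omega_I$ is the set of $x$ with
\[
|E(\tau_I,x',a_0)-2|\le CM^2R^{-1/2},\qquad\big||x''|-|\im\zeta(\tau_I,x',a_0)|\big|\le CM^2r/\tau_I.
\]

By \eqref{eq:jac} and $d_1\ge2$, the first condition confines $x'$ to a set of measure $O(M^2R^{-1/2})$. For such $x'$ we have $|\im\zeta|\le R\re\zeta\lesssim1/\tau_I$. Since $M^2r\le1$, the second condition then confines $x''$ to a set of measure
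\[
\lesssim M^2r\tau_I^{-d_2}\lesssim M^{d_2+2}r\br{a_0}^{d_2}.
\]
Summing over $I$ gives \eqref{eq:Omega}.

\subsection{Step II: Error terms}
By Lemma \ref{lem:tail}, the region $|x''|>32\br{a_0}$ contributes $O(1)$ to the left side of \eqref{claim:gain}. Call a function of $(x',a,x'')$ \emph{negligible} if its $L^1(dx)$ norm over $\{|x''|\le32\br{a_0}\}$ is $O(R^{s_1}M^{-1/4})$, uniformly in $a\in B$. Put
\[
t_0=\frac{\br{a_0}}{M^2R},\qquad\Pi=G_0(t_0),
\]
and let $*$ denote convolution in $x''$. Split $\cK^1=\cK^{\rm g}+\cK^{\rm b}$, where $\cK^{\rm g}$ is the part of \eqref{eq:K1} on which $(\tau,x',a)$ is good.

The terms $\cK^0$ and $\cK^\infty$ are negligible by \eqref{eq:ends}, since $d_2/2\le s_1-1/2$. The term $\cK^{\rm b}$ is negligible by Lemmas \ref{lem:G} and \ref{lem:mass}. The convolutions of these three terms with the probability density $\Pi$ obey the same estimates, so they are negligible as well.

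If $x\notin\Omega$, then \eqref{eq:near} fails for every good triple. So the weight in \eqref{eq:G} and Lemma \ref{lem:mass} show that $\mathbf 1_{\Omega^c}\cK^{\rm g}$ is negligible.

At a good triple we have $\re\zeta\gtrsim1/(R\tau)\gtrsim Mt_0$. Hence, for $\gamma\in\{\nu,\nu-1\}$,
\[
\|\widetilde G_\gamma(\zeta)-\widetilde G_\gamma(\zeta)*\Pi\|_1\le(\re\zeta)^\gamma\int_0^{t_0}\|G_{\gamma+1}(\zeta+t)\|_1\,dt\lesssim M^{-1}R^{(d_2-1)/2}.
\]
So $\cK^{\rm g}-\cK^{\rm g}*\Pi$ is negligible. Altogether,
\[
\cK-\mathbf 1_\Omega(\cK*\Pi)=\mathbf 1_{\Omega^c}\cK+\mathbf 1_\Omega(\cK-\cK*\Pi)
\]
is negligible. Since $\|b\|_1\le1$, its contribution to \eqref{claim:gain} is $O(R^{s_1}M^{-1/4})$.

\subsection{Step III: The main term}
We have $\int(\cK*\Pi)(x',a,x'')b(a)\,da=W_R(b\otimes\Pi)(x)$, and $W_R$ is a contraction on $L^2$. By the Cauchy-Schwarz inequality and \eqref{eq:Omega},
\[
\|W_R(b\otimes\Pi)\|_{L^1(\Omega)}\lesssim|\Omega|^{1/2}r^{-d_1/2}t_0^{-d_2/2}\lesssim M^{(3d_2+5)/2}N^{-(d_1-1)/2}R^{s_1}\le N^{-1/4}R^{s_1}.
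\]
This proves \eqref{claim:gain}. \qed

\section{Proof of the claim (\ref{claim:fail}) for \texorpdfstring{$d_1=1$}{d1=1}}\label{sec:fail}

Let $d_1=1$, $1<p<2$, $\beta=1/p-1/2$ and $s=s(p)=d_2\beta$. Let $h_k$ be the $L^2$-normalized Hermite functions, and put $h_k^\lambda(x')=|\lambda|^{1/4}h_k(|\lambda|^{1/2}x')$. We use two classical facts:
\begin{equation}\label{eq:hermite}
\|h_k\|_p\sim[k]^{\beta/2},\qquad h_k(y)=\gamma_k\Big(\cos\big(\sqrt{[k]}\,y-\tfrac{k\pi}2\big)+O([k]^{-1/2})\Big).
\end{equation}
Here $\gamma_k\sim[k]^{-1/4}$, and the error is uniform for $y$ in bounded sets; see \cite[Lemma 1.5.2]{Tha} and \cite[(8.22.8)]{Sze}.

Let $e_1$ be the first basis vector of $\R^{d_2}$. Let $\mathcal S_0$ be the space of $f\in\mathcal S(\R^d)$ with $f^\lambda=0$ for $|\lambda-e_1|\ge1/2$. For $f\in\mathcal S_0$ and $v\in\R^{d_2}\setminus\{0\}$, put
\[
c_k(f,\lambda)=\int f^\lambda h_k^\lambda\,dx',\qquad\lambda_k(v)=\frac{[k]\,v}{4|v|^3},\qquad\mathcal N(f,v)=|v|^\beta\Big(\sum_k|c_k(f,\lambda_k(v))|^{p'}\Big)^{1/p'}.
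\]
Note that $\mathcal N(f,v)=0$ unless $v\cdot e_1>0$.

Suppose that \eqref{claim:fail} is false. We shall deduce that
\begin{equation}\label{eq:limit}
\int_{\R^{d_2}}\mathcal N(f,v)^p\frac{dv}{|v|^{d_2}}\lesssim\|f\|_p^p\qquad(f\in\mathcal S_0),
\end{equation}
and then show that \eqref{eq:limit} is impossible.

\subsection{Step I: The limit of large times}
The Hermite expansion of a Schwartz function converges in the Schwartz topology, and this remains true with a smooth parameter $\lambda$ in a compact set not containing $0$. So it suffices to prove \eqref{eq:limit} when only finitely many $c_k(f,\cdot)$ are nonzero.

Let $g=\cL^{-s/2}f$. Then $t^{-s}(I+t^2\cL)^{s/2}g\to f$ in $\mathcal S$ as $t\to\infty$. Our assumption and (P1) give
\begin{equation}\label{eq:limsup}
\limsup_{t\to\infty}\big\|t^{d_2/2}(\cos(t\sL)g)(x',tv)\big\|_{L^p(dx'dv)}=\limsup_{t\to\infty}t^{-s}\|\cos(t\sL)g\|_p\lesssim\|f\|_p.
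\end{equation}

The function $(\cos(t\sL)g)(x',tv)$ is a constant multiple of the finite sum
\[
\sum_\pm\sum_k\int e^{it(\lambda\cdot v\pm\sqrt{[k]|\lambda|})}([k]|\lambda|)^{-s/2}c_k(f,\lambda)h_k^\lambda(x')\,d\lambda.
\]
Let $v\cdot e_1>0$. The phase with the plus sign has no critical point on the support. The phase with the minus sign has the unique critical point $\lambda=\lambda_k(v)$, with critical value $-[k]/(4|v|)$. The reciprocal of its Hessian determinant has modulus $|\det\partial_v\lambda_k|=2(|\lambda|/|v|)^{d_2}$. By stationary phase,
\[
t^{d_2/2}(\cos(t\sL)g)(x',tv)=\sum_ke^{-it[k]/(4|v|)}\,\Gamma_k(x',v)+o(1),
\]
locally uniformly in $\{v\cdot e_1>0\}$, where
\[
|\Gamma_k(x',v)|=c\,([k]|\lambda|)^{-s/2}\Big(\frac{|\lambda|}{|v|}\Big)^{d_2/2}|c_k(f,\lambda)|\,|h_k^\lambda(x')|,\qquad\lambda=\lambda_k(v),
\]
and $c>0$ depends only on $d_2$.

Let $F(x',v,\vartheta)$ be continuous and $2\pi$-periodic in $\vartheta$. Over a compact subset of $\{v\ne0\}$, the integral of $F(x',v,t/(4|v|))$ tends to the integral of the $\vartheta$-mean of $F$. For trigonometric polynomials in $\vartheta$ this is the Riemann-Lebesgue lemma in the variable $1/|v|$, and the general case follows by uniform approximation. Exhausting $\{v\cdot e_1>0\}$ by compact sets, we obtain from \eqref{eq:limsup}
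\[
\int_{v\cdot e_1>0}\int_\R\int_0^{2\pi}\Big|\sum_ke^{-i[k]\vartheta}\Gamma_k(x',v)\Big|^pd\vartheta\,dx'dv\lesssim\|f\|_p^p.
\]
Apply the Hausdorff-Young inequality in $\vartheta$, and then Minkowski's inequality, using $p'\ge p$. This gives
\[
\int_{v\cdot e_1>0}\Big(\sum_k\|\Gamma_k(\cdot,v)\|_p^{p'}\Big)^{p/p'}dv\lesssim\|f\|_p^p.
\]
If $\Gamma_k(\cdot,v)\ne0$, then $|\lambda_k(v)|\sim1$ and so $[k]\sim|v|^2$. By \eqref{eq:hermite},
\[
\|\Gamma_k(\cdot,v)\|_p\sim|v|^{-s-d_2/2+\beta}|c_k(f,\lambda_k(v))|=|v|^{\beta-d_2/p}|c_k(f,\lambda_k(v))|.
\]
This proves \eqref{eq:limit}.

\subsection{Step II: Test functions}
Choose an even $\phi_1\in C_c^\infty(-1,1)$ with $\phi_1\ge0$ and $\int\phi_1=1$, so that $\widehat{\phi_1}\ge\cos1$ on $[-1,1]$. Choose $\phi_2\in\mathcal S(\R^{d_2})$ such that $\widehat{\phi_2}$ is supported in $|\lambda-e_1|\le1/2$ and equals $1$ on $|\lambda-e_1|\le1/4$. Put
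\[
f_j(x)=e^{i2^jx'}\phi_1(x')\phi_2(x'')\in\mathcal S_0.
\]
Let $|\lambda-e_1|\le1/4$, and suppose that $\mu=\sqrt{[k]|\lambda|}$ satisfies $|\mu-2^j|\le1$. Then $[k]\sim4^j$, and \eqref{eq:hermite} gives, for large $j$,
\begin{equation}\label{eq:coef}
|c_k(f_j,\lambda)|\gtrsim[k]^{-1/4}\Big(\widehat{\phi_1}(\mu-2^j)-|\widehat{\phi_1}(\mu+2^j)|-C[k]^{-1/2}\Big)\gtrsim2^{-j/2}.
\end{equation}

Let $\mathcal V$ be a ball centered at $e_1/2$, so small that the sets $2^j\mathcal V$ are disjoint and $|v/(2|v|^2)-e_1|\le1/8$ on $\mathcal V$. Let $v\in2^j\mathcal V$. At $\lambda=\lambda_k(v)$ we have $\mu=[k]/(2|v|)$ and $\lambda=\mu v/(2|v|^2)$. For large $j$, the condition $|\mu-2^j|\le1$ therefore holds for $\sim2^j$ values of $k$, and it implies $|\lambda-e_1|\le1/4$. By \eqref{eq:coef}, there is $j_0$ such that
\[
\mathcal N(f_j,v)\gtrsim2^{j\beta}2^{-j/2}2^{j/p'}=1\qquad(v\in2^j\mathcal V,\ j>j_0).
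\]

Now let $f=\sum_{j=j_0+1}^{j_0+J}\varepsilon_jf_j$, with independent random signs $\varepsilon_j$. Since $\mathcal N(\cdot,v)^p$ is convex, Jensen's inequality gives $\mathbb E\,\mathcal N(f,v)^p\ge\mathcal N(f_j,v)^p$ for each $j$ in the sum. So the expectation of the left side of \eqref{eq:limit} is $\gtrsim J$. All the $f_j$ have the same modulus, and hence
\[
\mathbb E\|f\|_p^p\le\int(\mathbb E|f|^2)^{p/2}dx=J^{p/2}\|\phi_1\otimes\phi_2\|_p^p.
\]
Thus \eqref{eq:limit} gives $J\lesssim J^{p/2}$ for all $J$, which is false since $p<2$. This proves \eqref{claim:fail} and completes the proof of Theorem \ref{thm:main}. \qed

\section{Bilinear estimates}\label{sec:bil}

We now prove Theorem \ref{thm:bil}. Let $f\in L^2\cap L^{p_1}$ and $g\in L^2\cap L^{p_2}$. Choose $\varphi\in C_c^\infty(1/2,2)$ with $\sum_{j\in\mathbb Z}\varphi(2^jt)=1$ for $t>0$. As in \cite{BMS}, write $\cB^\alpha=\sum_{j\ge0}\cB_j^\alpha$, where $\cB_j^\alpha$ corresponds to the function
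\[
m_j(u)=(1-|u|^2)_+^\alpha\,\varphi\big(2^j(1-|u|^2)\big),\qquad u\in\R^2,
\]
of the pair $(\sL\otimes I,I\otimes\sL)$. This function is even in each variable and supported in the unit disc. With $C_t=\cos(t\sL)\chi(\sL)$, Fourier inversion gives
\[
\cB_j^\alpha(f,g)=\frac1{4\pi^2}\int_{\R^2}\widehat{m_j}(t_1,t_2)\,C_{t_1}f\;C_{t_2}g\,dt_1dt_2.
\]
By the asymptotics of the Fourier transform of the circle, for every $\alpha'\ge0$,
\[
|\widehat{m_j}(t)|\lesssim2^{-j(\alpha+1)}(1+|t|)^{-1/2}(1+2^{-j}|t|)^{-1-\alpha'}\le2^{j(\alpha'-\alpha)}(1+|t|)^{-3/2-\alpha'}.
\]
If $\alpha'>1/2+s(p_1)+s(p_2)$, we can write $3/2+\alpha'=n_1+n_2$ with $n_i>1+s(p_i)$. Then, pointwise,
\[
|\cB_j^\alpha(f,g)|\lesssim2^{j(\alpha'-\alpha)}\int_\R\frac{|C_tf|}{(1+|t|)^{n_1}}\,dt\int_\R\frac{|C_tg|}{(1+|t|)^{n_2}}\,dt.
\]
Apply H\"older's inequality, which is valid also for $p<1$. Then apply Minkowski's inequality and \eqref{eq:local} to each factor. We obtain
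\begin{equation}\label{eq:Bj}
\|\cB_j^\alpha(f,g)\|_p\lesssim2^{j(\alpha'-\alpha)}\|f\|_{p_1}\|g\|_{p_2}.
\end{equation}
Choosing $\alpha'<\alpha$ and summing over $j$ proves (1).

In particular, \eqref{eq:Bj} holds at $(p_1,p_2)=(1,1)$ for $\alpha'>d-1/2$, and at $(1,2)$ for $\alpha'>d/2$. It also holds at $(2,2)$ with $\alpha'=0$. Indeed, $m_j(u)=\int k_j(t)e^{it|u|^2}dt$ with $\|k_j\|_1\lesssim2^{-j\alpha}$, so that $\cB_j^\alpha(f,g)=\int k_j(t)(e^{it\cL}f)(e^{it\cL}g)\,dt$. At these three points, the expression $d(1/p-1)-(1/p_2-1/2)$ takes the values $d-1/2$, $d/2$ and $0$, and it is affine in $(1/p_1,1/p_2)$. Bilinear complex interpolation \cite[Section 7.2]{Gra} therefore gives (2) for $p_1\le p_2$. The case $p_2\le p_1$ is symmetric.

Finally, $s(p_i)\le(d-1)/2$, so (1) covers all exponents when $\alpha>d-1/2$. If $0<\alpha\le d-1/2$, the Euclidean mean on $\R^d$ is unbounded from $L^1\times L^1$ to $L^{1/2}$ \cite[Proposition 4.2]{BGSY}. By Lemma \ref{lem:transplant}, so is $\cB^\alpha$. \qed

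\begin{thebibliography}{MMN23}

\bibitem[BMS25]{BMS} S. Bagchi, Md N. Molla and J. Singh, \emph{Bilinear Bochner-Riesz means for Grushin operators}, arXiv:2505.18509.

\bibitem[BGSY15]{BGSY} F. Bernicot, L. Grafakos, L. Song and L. Yan, \emph{The bilinear Bochner-Riesz problem}, J. Anal. Math. \textbf{127} (2015), 179--217.

\bibitem[CO16]{CO} P. Chen and E. M. Ouhabaz, \emph{Weighted restriction type estimates for Grushin operators and application to spectral multipliers and Bochner-Riesz summability}, Math. Z. \textbf{282} (2016).

\bibitem[FS72]{FS} C. Fefferman and E. M. Stein, \emph{$H^p$ spaces of several variables}, Acta Math. \textbf{129} (1972), 137--193.

\bibitem[Gra14]{Gra} L. Grafakos, \emph{Modern Fourier analysis}, third edition, Springer, 2014.

\bibitem[GHK02]{GHK} P. Greiner, D. Holcman and Y. Kannai, \emph{Wave kernels related to second-order operators}, Duke Math. J. \textbf{114} (2002).

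\bibitem[Heb93]{Heb} W. Hebisch, \emph{Multiplier theorem on generalized Heisenberg groups}, Colloq. Math. \textbf{65} (1993).

\bibitem[Hul84]{Hul} A. Hulanicki, \emph{A functional calculus for Rockland operators on nilpotent Lie groups}, Studia Math. \textbf{78} (1984).

\bibitem[JT14]{JT} K. Jotsaroop and S. Thangavelu, \emph{$L^p$ estimates for the wave equation associated to the Grushin operator}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{13} (2014).

\bibitem[KST82]{KST} C. E. Kenig, R. J. Stanton and P. A. Tomas, \emph{Divergence of eigenfunction expansions}, J. Funct. Anal. \textbf{46} (1982).

\bibitem[LW20]{LW} H. Liu and M. Wang, \emph{Boundedness of the bilinear Bochner-Riesz means in the non-Banach triangle case}, Proc. Amer. Math. Soc. \textbf{148} (2020).

\bibitem[MM14]{MM14} A. Martini and D. M\"uller, \emph{A sharp multiplier theorem for Grushin operators in arbitrary dimensions}, Rev. Mat. Iberoam. \textbf{30} (2014).

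\bibitem[MM24]{MM24} A. Martini and D. M\"uller, \emph{An FIO-based approach to $L^p$-bounds for the wave equation on 2-step Carnot groups: the case of M\'etivier groups}, arXiv preprint, 2024.

\bibitem[MMN23]{MMN} A. Martini, D. M\"uller and S. Nicolussi Golo, \emph{Spectral multipliers and wave equation for sub-Laplacians: lower regularity bounds of Euclidean type}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem[MS12]{MS} A. Martini and A. Sikora, \emph{Weighted Plancherel estimates and sharp spectral multipliers for the Grushin operators}, Math. Res. Lett. \textbf{19} (2012).

\bibitem[Mey06]{Mey} R. Meyer, \emph{$L^p$-estimates for the wave equation associated to the Grushin operator}, Ph.D. thesis, Kiel, 2006.

\bibitem[Miy80]{Miy} A. Miyachi, \emph{On some estimates for the wave equation in $L^p$ and $H^p$}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{27} (1980).

\bibitem[MSe15]{MSe} D. M\"uller and A. Seeger, \emph{Sharp $L^p$ bounds for the wave equation on groups of Heisenberg type}, Anal. PDE \textbf{8} (2015).

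\bibitem[MSt94]{MSt94} D. M\"uller and E. M. Stein, \emph{On spectral multipliers for Heisenberg and related groups}, J. Math. Pures Appl. \textbf{73} (1994).

\bibitem[MSt99]{MSt99} D. M\"uller and E. M. Stein, \emph{$L^p$-estimates for the wave equation on the Heisenberg group}, Rev. Mat. Iberoam. \textbf{15} (1999).

\bibitem[Nie22]{Nie} L. Niedorf, \emph{A $p$-specific spectral multiplier theorem with sharp regularity bound for Grushin operators}, Math. Z. \textbf{301} (2022).

\bibitem[Per80]{Per} J. C. Peral, \emph{$L^p$ estimates for the wave equation}, J. Funct. Anal. \textbf{36} (1980).

\bibitem[Pre26a]{Prod} \emph{An FIO-based approach to $L^p$-bounds for the wave equation on two-step Carnot groups: the case of a direct product of multiple M\'etivier groups and abelian groups}, arXiv:2612.39332.

\bibitem[Pre26b]{Free} \emph{Sharp $L^p$-bounds for the wave equation on the free two-step Carnot group on three generators}, arXiv:2612.39557.

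\bibitem[Pre26c]{Thr} \emph{Sharp spectral multiplier thresholds on two-step stratified Lie groups}, arXiv:2612.37612.

\bibitem[RS08]{RS} D. W. Robinson and A. Sikora, \emph{Analysis of degenerate elliptic operators of Gru\v sin type}, Math. Z. \textbf{260} (2008).

\bibitem[SSS91]{SSS} A. Seeger, C. D. Sogge and E. M. Stein, \emph{Regularity properties of Fourier integral operators}, Ann. of Math. \textbf{134} (1991).

\bibitem[Sin26]{Sin} J. Singh, \emph{On Bochner-Riesz means for the Grushin operator and applications}, arXiv:2612.43647.

\bibitem[Sze75]{Sze} G. Szeg\H o, \emph{Orthogonal polynomials}, fourth edition, American Mathematical Society, 1975.

\bibitem[Tha93]{Tha} S. Thangavelu, \emph{Lectures on Hermite and Laguerre expansions}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
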